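\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bP}{\mathbb P}
\newcommand{\bC}{\mathbb C}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\nc}{\mathrm{nc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}

\title{Irreducibility of moduli of elliptic surfaces in positive characteristic}
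\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in every characteristic other than $2$ and $3$, elliptic surfaces with a section and nonconstant $j$-invariant form an irreducible family once the base genus and the Euler characteristic are fixed. We also list the irreducible components of the full moduli stack and show that it is connected. The proof compares twisted stable maps with a compactification by spectral curves.
\end{abstract}

\maketitle

\section{Introduction}

Deligne and Mumford \cite{DM} showed that the moduli space of curves of a given genus is irreducible in every characteristic. Over $\bC$ this had long been known from the topology of branched covers. For elliptic surfaces, the topological argument is again available over $\bC$, since the $j$-invariant presents the base curve as a branched cover of the line. The purpose of this paper is to prove irreducibility in positive characteristic.

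Fix $g\ge 0$ and $n\ge 1$. Let $\cW_{g,n}$ be the stack of minimal Weierstrass models of elliptic surfaces $X\to C$ with a section, where $C$ has genus $g$ and $\chi(\cO_X)=n$. Let $\cW^{\nc}_{g,n}$ be the open substack on which the $j$-invariant is nonconstant.

\begin{theorem}[see Theorems \ref{thm:complex} and \ref{thm:charp}]\label{thm:intro1}
Over every algebraically closed field of characteristic different from $2$ and $3$, and for all $g\ge0$ and $n\ge1$, the stack $\cW^{\nc}_{g,n}$ is irreducible of dimension $10n+2g-2$.
\end{theorem}

There is no condition relating the characteristic to $g$ or $n$. Surfaces with additive fibers or with inseparable $j$-invariant are included. Adding the isotrivial surfaces, we obtain all the components.

\begin{theorem}[see Section \ref{sec:isotrivial}]\label{thm:intro2}
Over the same fields, $\cW_{g,n}$ is connected. Its irreducible components are the closures of the following loci.
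\begin{center}
\begin{tabular}{l|l|l}
locus & dimension & is a component\\ \hline
$j$ nonconstant & $10n+2g-2$ & always\\
$j=0$ & $6n+3g-3$ & if and only if $g\ge 4n+1$\\
$j=1728$ & $4n+3g-3$ & if and only if $g\ge 6n+1$\\
$j$ constant, $j\ne0,1728$ & $2n+3g-2$ & if and only if $g\ge 8n$
\end{tabular}
\end{center}
In particular, $\cW_{g,n}$ is irreducible if and only if $g\le 4n$.
\end{theorem}

When $g$ is small compared with $n$, these statements follow from Riemann--Roch. The difficulty is the case of large $g$, where the base is a special curve. One would like to specialize from characteristic zero using the proper stack of twisted stable maps to $\overline{\mathcal M}_{1,1}$. That stack has extra components and singularities, which come from contracted curves and from inseparable maps. Connectedness of its special fiber therefore does not give irreducibility.

We get around this by equipping each stable map with a section of a sufficiently positive line bundle pulled back from the $j$-line, and recording only the characteristic polynomial of the section. This forgets the moduli of contracted curves. Our main estimate, Proposition \ref{prop:codim}, shows that limits with a contracted or inseparable component give a subset of codimension at least two in the special fiber of the resulting projective scheme. A general curve section avoids this subset. It is connected by specialization, and it lies in the smooth locus of the stack of twisted stable maps.

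We do not treat characteristics $2$ and $3$. There $\overline{\mathcal M}_{1,1}$ is not tame, and the two special values of $j$ used in our estimate coincide.

\subsection{Previous results}
The moduli spaces considered here were constructed and studied by Seiler \cite{Sei87,Sei88}; see also \cite[Chapter I]{FM} for the complex theory. We claim no novelty in characteristic zero, but include a proof of the statement that we need. To our knowledge, Theorem \ref{thm:intro1} was not known for general $g$ in characteristic $p\le 12n$. For $p>12n$, the $j$-map has degree less than $p$, which is the range of Fulton's specialization method for Hurwitz spaces \cite{Ful}.

The closest results in small characteristic are due to Christ, He and Tyomkin. They used tropical geometry to prove irreducibility of the Severi varieties of the plane \cite{CHT23} and of the classical Hurwitz spaces \cite{CHT25} in every characteristic. Our covers have two non-simple fibers, and an elliptic surface involves the further choice of a square root of a line bundle. We use neither their theorems nor their method.

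Degenerating elliptic surfaces by means of twisted stable maps is a technique of Abramovich--Vistoli \cite{AV} and Ascher--Bejleri \cite{AB19,AB23}. The use of Zariski's connectedness principle follows \cite{DM,Ful}. Our parameter count resembles those for Severi varieties \cite{Har}. The finite limits in Section \ref{sec:limits} are branchvarieties in the sense of \cite{AK}, and the constraint imposed by a contracted elliptic tail is familiar from \cite{Vak}.

\subsection{Structure of the paper}
\textbf{Section} \ref{sec:moduli} introduces the moduli stacks and computes their dimensions. \textbf{Section} \ref{sec:complex} treats the complex case. In \textbf{Section} \ref{sec:spectral} we construct the compactification by spectral curves and prove the codimension estimate. We deduce \textbf{Theorem} \ref{thm:intro1} in \textbf{Section} \ref{sec:charp} and \textbf{Theorem} \ref{thm:intro2} in \textbf{Section} \ref{sec:isotrivial}.

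\section{Elliptic surfaces and their moduli}\label{sec:moduli}

Throughout, $k$ is an algebraically closed field of characteristic different from $2$ and $3$, and
\[
d=12n,\qquad b=10n+2g-2.
\]
We drop the subscripts $g,n$ when they are fixed.

\subsection{Weierstrass data}
We refer to \cite{Mir} for the correspondence between elliptic surfaces with a section and their Weierstrass equations $y^2=x^3+Ax+B$.

\begin{definition}
The stack $\cW$ over $\bZ[1/6]$ parametrizes quadruples $(C,L,A,B)$, where $C$ is a smooth projective connected curve of genus $g$, $L$ is a line bundle of degree $n$, $A\in H^0(L^4)$ and $B\in H^0(L^6)$. We require that $4A^3+27B^2\ne0$, and that no point $x$ has both $v_x(A)\ge4$ and $v_x(B)\ge6$.
\end{definition}

In place of $j$ we use the function
\[
u=A^3/B^2,\qquad\text{so that}\qquad j=1728\,\frac{4u}{4u+27}.
\]
The values $u=0,\infty$ correspond to $j=0,1728$. Let $\cH\subset\cW^{\nc}$ be the open substack on which $A$ and $B$ have no common zero and $u$ is separable. On $\cH$ the map $u:C\to\bP^1$ has degree $d$.

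\begin{lemma}\label{lem:lower}
Every irreducible component of $\cW_k$ has dimension at least $b$, and $\cW^{\nc}_k$ is nonempty.
\end{lemma}

\begin{proof}
The stack of pairs $(C,L)$ is smooth of dimension $4g-4$. Locally on it, the cohomology of $L^4\oplus L^6$ is computed by a map of vector bundles $K^0\to K^1$, and $\cW_k$ is open in the kernel of this map. The difference of the ranks is $10n+2-2g$, which gives the bound.

For an example, let $C$ be the curve $w^2=F(x)$ with $F$ squarefree of degree $2g+1$, and take $L=\cO_C(n\infty)$, $A=1$ and $B=x^{3n}$. These sections have no common zero, and $u$ is nonconstant.
\end{proof}

\subsection{Counting parameters}
Let $\Omega\supset k$ be algebraically closed. We say that an object over $\Omega$ \emph{depends on at most $e$ parameters} if it descends to an algebraically closed subfield of transcendence degree at most $e$ over $k$. The next lemma makes no separability assumption, and this is essential later.

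\begin{lemma}\label{lem:parameters}
Let $C$ be a smooth projective connected curve of genus $h$ over $\Omega$. Let $u$ be a nonconstant function on $C$ whose zeros and poles form a set $S$ of $s$ points. Then $(C,u)$ depends on at most $2h-2+s$ parameters.
\end{lemma}

\begin{proof}
In characteristic $p$, if $du=0$ then $u$ is a $p$-th power, and its $p$-th root has the same set of zeros and poles. So we may assume $du\neq0$. Consider the stack of pointed curves with a function having the given orders at the marked points and no other zeros or poles. Its infinitesimal automorphisms and first-order deformations at $(C,S,u)$ are $\mathbb H^0$ and $\mathbb H^1$ of the complex
\[
T_C(-S)\longrightarrow\cO_C,\qquad \partial\longmapsto \partial(u)/u,
\]
placed in degrees $0$ and $1$. The map is injective, with cokernel of length $2h-2+s$. Thus the locus $du\ne0$ is a Deligne--Mumford stack of dimension at most $2h-2+s$.
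\end{proof}

\begin{lemma}\label{lem:finite}
Suppose that $u$ is nonconstant. Then $(C,u,\dv A,\dv B)$ determines $(C,L,A,B)$ up to finitely many choices. The latter descends to any algebraically closed field of definition of the former.
\end{lemma}

\begin{proof}
We have $L^2\cong\cO_C(\dv B-\dv A)$. There are finitely many such $L$, all defined over the smaller field. Given $L$, the sections $A,B$ are determined up to scalars $\alpha,\beta$ with $\alpha^3=\beta^2$. Such a pair has the form $(\lambda^4,\lambda^6)$, so it comes from an automorphism of $L$.
\end{proof}

\begin{prop}\label{prop:dense}
The stack $\cW^{\nc}_k$ has pure dimension $b$, and $AB$ has only simple zeros at each of its generic points. In particular, $\cH_k$ is dense in $\cW^{\nc}_k$.
\end{prop}

\begin{proof}
Take a geometric generic point of a component, and let $s\le 10n$ be the number of distinct zeros of $AB$. Every zero or pole of $u$ is among them. Apply Lemma \ref{lem:parameters} and allow one more parameter for each remaining zero of $AB$. By Lemma \ref{lem:finite}, the quadruple depends on at most $2g-2+s$ parameters. Lemma \ref{lem:lower} now forces $s=10n$ and shows that the dimension is $b$. Hence $A$ and $B$ have simple, disjoint zeros. The zeros of $u$ have order exactly $3$, so $u$ is separable.
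\end{proof}

\subsection{Twisted stable maps}
Over $\bZ[1/6]$, the stack $\cX=\overline{\mathcal M}_{1,1}$ is the weighted projective stack $\bP(4,6)$, with coarse space the $u$-line. Thus $\cH$ parametrizes generically \'etale maps $f:C\to\cX$ from smooth curves of genus $g$ whose coarse map has degree $d$.

A balanced twisted stable map is a representable map $f:\cC\to\cX$ from a nodal curve with balanced cyclic stack structure at the nodes, such that the coarse map $u:C\to\bP^1$ is stable. We need the following case of \cite[Theorem 1.4.1 and Section 8.1]{AV}.

\begin{theorem}[Abramovich--Vistoli]
Unpointed balanced twisted stable maps to $\cX$ of genus $g$ and coarse degree $d$ form a proper algebraic stack $\cK$ over $\bZ[1/6]$.
\end{theorem}

Let $\cU\subset\cK$ be the open substack on which $u$ is nonconstant and separable on every irreducible component. It contains $\cH$ as an open substack.

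\begin{lemma}\label{lem:smooth}
The stack $\cU$ is smooth over $\bZ[1/6]$.
\end{lemma}

\begin{proof}
Consider a deformation of a geometric point $f:\cC\to\cX$ of $\cU$, and a small extension of its Artinian base. The stack of balanced twisted curves is smooth \cite{Ols07}, so the source lifts. The obstruction to lifting the map lies in $H^1(\cC,f^*T_\cX)$. Put $\Theta=\mathcal Hom(\Omega_\cC,\cO_\cC)$. Regluing the lifted source by a class $\xi\in H^1(\cC,\Theta)$ changes the obstruction by $df(\xi)$. The map $df:\Theta\to f^*T_\cX$ is generically an isomorphism on each component. Since $\cC$ is a tame stack of dimension one, $df$ is surjective on $H^1$. So the obstruction vanishes for a suitable lift of the source.
\end{proof}

\section{Irreducibility over the complex numbers}\label{sec:complex}

In this section we work over $\bC$ and argue by induction on $g$, with $n$ fixed. The result then holds over any algebraically closed field of characteristic zero.

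\begin{theorem}\label{thm:complex}
In characteristic zero, $\cH_g$ and $\cW^{\nc}_g$ are geometrically irreducible.
\end{theorem}

Call $f\in\cH_g$ \emph{simple} if $AB$ has simple zeros and $u$ has $b$ distinct branch values in $\bC^*$. By Riemann--Hurwitz, the monodromy of $u$ at each of these values is a transposition. By the Riemann existence theorem and Lemma \ref{lem:finite}, maps with fewer branch values depend on fewer than $b$ parameters. Hence simple maps are dense in $\cH_g$.

\subsection{Maps from curves with one node}
For $g\ge1$, let $\cN_g$ parametrize a map $f:C\to\cX$ in $\cH_{g-1}$, two distinct points $x,x'\in C$ at which $f$ is \'etale, and an isomorphism $f(x)\cong f(x')$. Gluing $x$ to $x'$ gives a morphism $\cN_g\to\cU_g$.

\begin{lemma}\label{lem:nodal}
If $\cH_{g-1}$ is irreducible, then so is $\cN_g$.
\end{lemma}

\begin{proof}
The map $\cN_g\to\cH_{g-1}$ is smooth, so it suffices to show that its fiber over a simple $f$ is irreducible. The degree of $f$ is $2d$. Label a general fiber as $\{\pm e_1,\dots,\pm e_d\}$, where the generic automorphism of $\cX$ acts by $-1$. The monodromy at each branch point is a reflection $e_i\leftrightarrow\pm e_l$ with $i\ne l$.

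The stack $\cX=[(\bC^2\setminus0)/\bC^*]$ is simply connected, so reflections of this form generate the monodromy group $G$. Also $G$ is transitive, because $C$ is connected. The pairs $\{i,l\}$ which occur therefore form a connected graph. After changing signs along a spanning tree, $G$ contains the symmetric group $S_d$. By transitivity it also contains a reflection $e_i\leftrightarrow-e_l$. So $G$ is the Weyl group of type $D_d$, which is transitive on ordered pairs $(v,w)$ of elements of the fiber with $w\ne\pm v$. This is the required irreducibility.
\end{proof}

We use the following classical fact \cite{Klu}. Two sequences of transpositions which generate $S_e$, and which have the same length and product, are related by Hurwitz moves $(\alpha,\beta)\mapsto(\beta,\beta^{-1}\alpha\beta)$ on adjacent terms and their inverses.

\begin{lemma}\label{lem:pinch}
If $g\ge 2n+2$, the closure in $\cU_g$ of every component of $\cH_g$ meets the image of $\cN_g$.
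\end{lemma}

\begin{proof}
Choose a simple map $f$ in the component. A standard system of loops gives $u$ a monodromy sequence $(\alpha,\beta,\tau_1,\dots,\tau_b)$ with product $1$. Here $\alpha$ and $\beta$ belong to $0$ and $\infty$ and have cycle types $3^{4n}$ and $2^{6n}$. They define a trivalent graph: its half-edges are the $d$ sheets, its vertices are the cycles of $\alpha$, and its edges are the cycles of $\beta$.

\emph{Step 1: the graph can be made connected.}
If it is disconnected, some $\tau_i=(x\,y)$ joins two components. Move this transposition to the position of $\tau_1$. The cycle of $\alpha\beta$ through $x$ traces a closed walk without backtracking, so it uses a nonseparating edge. A full twist conjugates all the $\tau_i$ by $(\alpha\beta)^{\pm1}$. We may therefore assume that $x$ lies on a nonseparating edge. Two further Hurwitz moves replace $\beta$ by $\tau_1\beta\tau_1$. This replaces the edges $\{x,\beta x\}$ and $\{y,\beta y\}$ by $\{y,\beta x\}$ and $\{x,\beta y\}$, which merges the two components. Repeat as needed.

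\emph{Step 2: finding a handle.}
The first two loops now enclose a disc containing $0,\infty$ and no other branch value. Its preimage is connected and has Euler characteristic $-2n$. If this preimage has genus $h$ and $c$ boundary circles, then $2h+c=2n+2$. Let $h_1,\dots,h_r$ be the genera of the components over the complementary disc. Then
\[
g=h+c-r+\sum h_i\le 2n+1+\sum h_i,
\]
so some $h_i$ is positive.

The corresponding cover of the disc is given by a transitive sequence of transpositions. Since its genus is positive, there is a transitive sequence with the same product and two fewer terms. Repeat the first term of that sequence twice more, and apply the fact recalled above. We obtain a disc $\Delta\subset\bC^*$ containing exactly three branch values, all with the same transposition. The only ramified component $S$ of $u^{-1}(\Delta)$ is a double cover of genus one with one boundary circle.

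\emph{Step 3: pinching.}
Over $\Delta$, the stack $\cX$ is analytically $\Delta\times B\mu_2$. So $f|_S$ is given by $u$ and a class in $H^1(S,\bZ/2)$. This class vanishes on one of the three nonzero elements of $H_1(S,\bZ/2)$. Each of these elements is the preimage of an arc joining two of the branch values.

Take a small disc around such an arc, with coordinate $z$ identifying it with the unit disc. Its preimage in $S$ is the annulus $w^2=(z-z_1)(z-z_2)$, on which $f$ factors through the chart $\Delta\to\cX$. Replace the annulus by
\[
w^2=(z-tz_1)(z-tz_2),\qquad 0\le t\le1,
\]
keeping the map unchanged outside it. This path stays in $\cH_g$ for $t>0$. At $t=0$ it acquires one nonseparating node, with trivial stabilizer and with both branches \'etale over $\cX$. That is a point in the image of $\cN_g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:complex}]
Suppose $g\le2n+1$. Then $H^1(L^6)=0$, and $H^1(L^4)=0$ unless $g=2n+1$ and $L^4\cong\omega_C$. Away from this exception, $\cW_g$ is open in a vector bundle over the irreducible stack of pairs $(C,L)$. The exceptional locus has dimension at most
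\[
(3g-4)+g+(6n+1-g)=12n<14n=b.
\]
By Lemma \ref{lem:lower}, $\cW_g$ is irreducible.

For $g\ge2n+2$, induction and Lemmas \ref{lem:nodal} and \ref{lem:pinch} place $\cH_g$ in one connected component of the smooth stack $\cU_g$. Hence $\cH_g$ is irreducible, and so is $\cW_g^{\nc}$ by Proposition \ref{prop:dense}.
\end{proof}

\section{A compactification by spectral curves}\label{sec:spectral}

In this section and the next, $k$ has characteristic $p\ge5$, and we work over the ring $R$ of Witt vectors of $k$. Put
\[
m=2g+3,\qquad D=b+md-g=10n+g-2+md.
\]

\subsection{The construction}
Let $\cP\to\cK$ parametrize a twisted stable map, with coarse map $u:C\to\bP^1$, together with a nonzero section
\[
y\in H^0(C,u^*\cO(m))
\]
up to scalar. It is the projectivization of a coherent sheaf on $\cK$, so it is proper over $R$. Its restriction $\cP_\cH$ to $\cH$ is a projective bundle of relative dimension $md-g$. By Proposition \ref{prop:dense}, Lemma \ref{lem:smooth} and Theorem \ref{thm:complex}, $\cP_\cH$ is irreducible and smooth over $R$ of relative dimension $D$.

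A proper algebraic stack over $R$ admits a surjection from a projective $R$-scheme \cite{Ols05}. Taking a component and normalizing, we obtain a normal integral projective $R$-scheme $Y$ which surjects onto the closure of $\cP_\cH$ in $\cP$. Replace $R$ by $H^0(Y,\cO_Y)$. This is again a complete discrete valuation ring with residue field $k$, and the generic fiber of $Y$ is now geometrically irreducible.

Over $Y$ we have a coarse map $u:C\to\bP^1_Y$, a line bundle $M$, and a section $y$ of $u^*\cO(m)\otimes M$ which is nonzero on every fiber. Let $V\subset\bP^1_Y$ be the open set over which $u$ is finite. Over $V$ it is flat of degree $d$, by the fiberwise criterion. Multiplication by $y$ has a characteristic polynomial
\[
z^d+c_1z^{d-1}+\dots+c_d,\qquad c_i\in H^0(V,\cO(im)\otimes M^i).
\]
The complement of $V$ is finite over a proper closed subset of $Y$, so it has codimension at least two. By normality the $c_i$ extend to $\bP^1_Y$.

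At a geometric point of $Y$, this polynomial is the product of the characteristic polynomials of $y$ on the normalizations of the noncontracted components. Indeed, the two agree on a dense open subset of $\bP^1$. If all the $c_i$ vanished, $y$ would vanish on these components. It would then vanish everywhere, because it is constant on each connected contracted subcurve. Thus $(c_1,\dots,c_d)$ defines a morphism to a weighted projective space, in which the coefficients of $c_i$ have weight $i$. Composing with a projective embedding gives
\[
\phi:Y\longrightarrow\bP^N_R .
\]

\begin{lemma}\label{lem:image}
Let $\cH'$ be a component of a geometric fiber of $\cH$ over $R$. Then $\phi$ maps the preimage of $\cH'$ onto a set of dimension $D$. In particular, $\phi(Y)$ has relative dimension $D$ over $R$.
\end{lemma}

\begin{proof}
On this preimage, $\phi$ factors through the surjection onto $\cP_{\cH'}$, which has dimension $D$. Since $u$ is separable and $md-d>2g-2$, a general $y$ takes $d$ distinct values on some fiber of $u$. For such $y$, the curve $C$ is the normalization of the spectral curve $z^d+c_1z^{d-1}+\dots+c_d=0$. So the value of $\phi$ determines $(C,u)$ and $y$ up to scalar. On $\cH$, the function $u$ determines $\dv A$ and $\dv B$. By Lemma \ref{lem:finite}, the map on $\cP_{\cH'}$ is generically finite.
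\end{proof}

\subsection{Limits with contracted or inseparable components}\label{sec:limits}
Let $Y^{\mathrm{bad}}\subset Y_k$ be the closed set of points which do not map to $\cU$.

\begin{prop}\label{prop:codim}
We have $\dim\phi(Y^{\mathrm{bad}})\le D-2$.
\end{prop}

\begin{proof}
Let $\xi$ be any point of $Y^{\mathrm{bad}}$, not necessarily closed. We show that $\phi(\xi)$ depends on at most $D-2$ parameters. Choose a map $T\to Y$ from the spectrum of a complete discrete valuation ring with algebraically closed residue field $\Omega$, taking the closed point to $\xi$ and the generic point to the generic point of $Y$. Let $C_T\to\bP^1_T$ be the coarse stable map, with special fiber $C_0$.

\emph{Step 1: the finite limit.}
The surface $C_T$ is normal, since it is a family of nodal curves with smooth generic fiber. Form the Stein factorization
\[
C_T\longrightarrow\overline C\longrightarrow\bP^1_T .
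\]
Then $\overline C$ is a normal surface, hence Cohen--Macaulay, hence finite and flat over $\bP^1_T$. Its special fiber $\overline C_0$ is generically reduced and has no embedded points. So it is a reduced connected curve of arithmetic genus $g$. By the projection formula, $y$ descends to $\overline C$.

The normalization of $\overline C_0$ is the disjoint union of the normalizations $C_1,\dots,C_r$ of the noncontracted components of $C_0$. Let $g_i$ be the genus of $C_i$, let $u_i$ be the restriction of $u$, and let $d_i=\deg u_i$. Let $s_i$ be the number of distinct zeros and poles of $u_i$. If $\delta$ is the total delta invariant of $\overline C_0$, then
\begin{equation}\label{eq:genus}
\sum_i(g_i-1)=g-1-\delta .
\end{equation}

Let $s$ be the number of points of $\overline C_0$ over $\{0,\infty\}$. The subscheme $u=0$ of $\overline C$ is finite and flat over $T$, with generic fiber $3\dv A$. Hence each of its connected components has degree divisible by $3$. Likewise, each connected component of $u=\infty$ has even degree. So $\overline C_0$ has at most $4n$ points over $0$ and at most $6n$ over $\infty$. Define
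\[
\epsilon=\delta+(10n-s),
\]
a sum of two nonnegative integers.

\emph{Step 2: $\phi(\xi)$ depends on at most $D-\epsilon$ parameters.}
By Lemma \ref{lem:parameters}, all the pairs $(C_i,u_i)$ descend to an algebraically closed field $\Omega_0$ with
\[
\operatorname{trdeg}_k\Omega_0\le\sum_i(2g_i-2+s_i).
\]
The pullback of $y$ lies in $\bigoplus_iH^0(C_i,u_i^*\cO(m))$, a space of dimension $md-\sum(g_i-1)$. It takes equal values at any two points over $\{0,\infty\}$ with the same image in $\overline C_0$. These are $\sum s_i-s$ linear conditions, defined over $\Omega_0$. They are independent because
\[
md_i-s_i\ge(m-2)d_i>2g_i-2 .
\]
So $y$ lies in a vector space $E$ defined over $\Omega_0$, of dimension $md-\sum(g_i-1+s_i)+s$. The point $\phi(\xi)$ is computed from the $(C_i,u_i)$ and the line spanned by $y$. By \eqref{eq:genus}, its transcendence degree is at most
\[
\operatorname{trdeg}_k\Omega_0+\dim E-1\le\sum_i(g_i-1)+md+s-1=D-\epsilon .
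\]
This finishes the proof if $\epsilon\ge2$. Assume from now on that $\epsilon\le1$.

\emph{Step 3: every $u_i$ is separable.}
Since $\epsilon\le1$, at least one of the two fibers of $\overline C_0$ over $0$ and $\infty$ has the maximal number of points and contains no singular point. Along that fiber, every ramification index is exactly $3$, or every index is exactly $2$. Each $C_i$ meets the fiber. As $p\ge5$, each $u_i$ is separable.

\emph{Step 4: the remaining case is an elliptic tail.}
Since $\xi$ does not map to $\cU$, Step 3 shows that $C_0$ has a contracted component. Compute the arithmetic genus of $C_0$ and compare with \eqref{eq:genus}. Each node between noncontracted branches contributes $1$ to $\delta$. Each maximal connected contracted subcurve, of arithmetic genus $h$ and with $a$ attaching points, contributes $h+a-1$. Stability requires $a\ge3$ when $h=0$.

Since $\delta\le1$, it follows that $C_0$ is the union of a smooth curve $C_1$ and a contracted curve of arithmetic genus one, attached at a single point $x$. In particular $\delta=\epsilon=1$. The curve $\overline C_0$ is then singular and unibranch at the image of $x$. Its local ring there contains no uniformizer of $C_1$, so every function in that ring has zero derivative at $x$.

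Apply this first to a local coordinate on $\bP^1$. We find that $x$ is one of the finitely many ramification points of the separable map $u_1$. Hence $x$ is defined over $\Omega_0$. Next apply it to $y$, using a local trivialization of $\cO(m)$ on $\bP^1$. We find that $dy(x)=0$. This is a linear condition defined over $\Omega_0$. It is nontrivial on $E=H^0(C_1,u_1^*\cO(m))$, because $u_1^*\cO(m)$ is very ample. The bound of Step 2 therefore improves from $D-1$ to $D-2$.
\end{proof}

\section{Irreducibility in positive characteristic}\label{sec:charp}

We now cut $Y$ by a linear space which avoids $\phi(Y^{\mathrm{bad}})$. We use the following connectedness theorem \cite[Theorem 2.1]{FL}. Let $\psi:Z\to\bP^N$ be a morphism from a complete irreducible variety over an algebraically closed field. Then the preimage of every linear space of codimension less than $\dim\psi(Z)$ is connected.

\begin{lemma}\label{lem:connected}
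There is a connected closed subset $\Gamma\subset Y_k$, disjoint from $Y^{\mathrm{bad}}$, which meets every closed subset $Y'\subset Y_k$ with $\dim\phi(Y')=D$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:image} and Proposition \ref{prop:codim}, a general linear space $\Lambda_k\subset\bP^N_k$ of codimension $D-1$ misses $\phi(Y^{\mathrm{bad}})$ and meets $\phi(Y_k)$ in dimension one. Put $\Gamma=\phi^{-1}(\Lambda_k)$. Every closed subset of $\bP^N_k$ of dimension $D$ meets $\Lambda_k$, so only the connectedness of $\Gamma$ needs proof.

Lift $\Lambda_k$ to a linear space $\Lambda\subset\bP^N_R$. Let $Y\to Z\to\bP^N_R$ be the Stein factorization of $\phi$, and let $Z_\Lambda\subset Z$ be the preimage of $\Lambda$. The scheme $Z$ is integral and projective over $R$, of dimension $D+1$, with geometrically irreducible generic fiber. By the connectedness theorem, the generic fiber of $Z_\Lambda$ is connected.

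Every irreducible component of $Z_\Lambda$ has dimension at least two, since $Z_\Lambda$ is locally cut out by $D-1$ equations. Its special fiber has dimension one, because $Z\to\bP^N_R$ is finite. So the generic fiber is dense in $Z_\Lambda$, and $Z_\Lambda$ is connected. A connected proper scheme over a complete local ring has connected special fiber. Finally, $Y\to Z$ is proper and surjective with connected fibers, so $\Gamma$ is connected.
\end{proof}

\begin{theorem}\label{thm:charp}
In characteristic $p\ge5$, the stack $\cW^{\nc}_k$ is irreducible of dimension $b$.
\end{theorem}

\begin{proof}
The set $\Gamma$ of Lemma \ref{lem:connected} maps into a single connected component $\cU'$ of $\cU_k$. Let $\cH'$ be any component of $\cH_k$, and let $Y'$ be the closure of its preimage in $Y_k$. By Lemma \ref{lem:image}, $\dim\phi(Y')=D$. So $Y'$ meets $\Gamma$, and the closure of $\cH'$ in $\cU_k$ meets $\cU'$. Hence $\cH'\subset\cU'$.

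By Lemma \ref{lem:smooth}, $\cU'$ is smooth and connected, and thus irreducible. Its open substack $\cH_k$ is irreducible as well. Proposition \ref{prop:dense} completes the proof.
\end{proof}

Together with Theorem \ref{thm:complex}, this proves Theorem \ref{thm:intro1}.

\section{The isotrivial components}\label{sec:isotrivial}

We again allow any characteristic other than $2$ and $3$. Let $\cI_0$ and $\cI_{1728}$ be the closed loci $A=0$ and $B=0$ in $\cW_k$. Let $\cI_*$ be the locus on which $j$ is any other constant.

\begin{lemma}\label{lem:isotrivial}
The loci $\cI_0$, $\cI_{1728}$ and $\cI_*$ are irreducible, of dimensions $6n+3g-3$, $4n+3g-3$ and $2n+3g-2$ respectively.
\end{lemma}

\begin{proof}
For $e\in\{2,4,6\}$, let $\cR_e$ be the stack of triples $(C,L,F)$ with $\deg L=n$ and $0\ne F\in H^0(L^e)$. It is smooth over the stack of smooth curves of genus $g$. Its fiber over $C$ is a $\mu_e$-gerbe over
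\[
\Sym^{en}C\times_{\Pic^{en}C}\Pic^nC,
\]
where the second factor maps by $L\mapsto L^e$. This \'etale cover of $\Sym^{en}C$ is connected, since the Abel--Jacobi map is surjective on fundamental groups. By \cite{DM}, $\cR_e$ is irreducible of dimension $en+3g-3$.

The loci $\cI_0$ and $\cI_{1728}$ are nonempty open substacks of $\cR_6$ and $\cR_4$. On $\cI_*$ we have $A^3=cB^2$ for a constant $c\ne0,-27/4$. Putting $F=B/A$ gives $(A,B)=(cF^2,cF^3)$, so $F$ is a regular section of $L^2$. Minimality says exactly that $F$ has simple zeros. Thus $\cI_*$ is the image of a nonempty open substack of $\cR_2\times\mathbb A^1$, under a map which is bijective on geometric points and on their automorphism groups.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intro2}]
By Theorem \ref{thm:intro1} and Lemma \ref{lem:isotrivial}, $\cW_k$ is the union of four irreducible loci with the stated dimensions. The open locus $\cW_k^{\nc}$ always gives a component.

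No isotrivial locus lies in the closure of another. Indeed, they are pairwise disjoint, $\cI_0$ and $\cI_{1728}$ are closed, and $\cI_*$ has smaller dimension than either. An isotrivial locus of dimension less than $b$ does not give a component, by Lemma \ref{lem:lower}. One of dimension at least $b$ cannot lie in the boundary of $\cW^{\nc}_k$, so it does give a component. Comparing dimensions yields the three inequalities in the table.

For connectedness, take $(C,L,A,B)$ such that $AB$ has simple zeros. The families $(tA,B)$ and $(A,tB)$, for $t\in\mathbb A^1$, lie in $\cW_k$. They join $\cW^{\nc}_k$ to $\cI_0$ and to $\cI_{1728}$. If $F\in H^0(L^2)$ has simple zeros, the family $(tF^2,F^3)$, for $4t^3+27\ne0$, joins $\cI_*$ to $\cI_0$.
\end{proof}

\begin{thebibliography}{CHT25}

\bibitem[AB19]{AB19} K. Ascher and D. Bejleri, \emph{Moduli of fibered surface pairs from twisted stable maps}, Math. Ann. 374 (2019), 1007--1032.

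\bibitem[AB23]{AB23} K. Ascher and D. Bejleri, \emph{Compact moduli of elliptic K3 surfaces}, Geom. Topol. 27 (2023); arXiv:1902.10686.

\bibitem[AK10]{AK} V. Alexeev and A. Knutson, \emph{Complete moduli spaces of branchvarieties}, J. Reine Angew. Math. 639 (2010), 39--71.

\bibitem[AV02]{AV} D. Abramovich and A. Vistoli, \emph{Compactifying the space of stable maps}, J. Amer. Math. Soc. 15 (2002), 27--75.

\bibitem[CHT23]{CHT23} K. Christ, X. He and I. Tyomkin, \emph{On the Severi problem in arbitrary characteristic}, Publ. Math. IH\'ES 137 (2023), 1--45.

\bibitem[CHT25]{CHT25} K. Christ, X. He and I. Tyomkin, \emph{The irreducibility of Hurwitz spaces and Severi varieties on toric surfaces}, preprint, 2025.

\bibitem[DM69]{DM} P. Deligne and D. Mumford, \emph{The irreducibility of the space of curves of given genus}, Publ. Math. IH\'ES 36 (1969), 75--109.

\bibitem[FL81]{FL} W. Fulton and R. Lazarsfeld, \emph{Connectivity and its applications in algebraic geometry}, Lecture Notes in Math. 862, Springer, 1981, 26--92.

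\bibitem[FM94]{FM} R. Friedman and J. Morgan, \emph{Smooth four-manifolds and complex surfaces}, Springer, 1994.

\bibitem[Ful69]{Ful} W. Fulton, \emph{Hurwitz schemes and irreducibility of moduli of algebraic curves}, Ann. of Math. 90 (1969), 542--575.

\bibitem[Har86]{Har} J. Harris, \emph{On the Severi problem}, Invent. Math. 84 (1986), 445--461.

\bibitem[Klu88]{Klu} P. Kluitmann, \emph{Hurwitz action and finite quotients of braid groups}, in Braids, Contemp. Math. 78 (1988), 299--325.

\bibitem[Mir89]{Mir} R. Miranda, \emph{The basic theory of elliptic surfaces}, ETS Editrice, Pisa, 1989.

\bibitem[Ols05]{Ols05} M. Olsson, \emph{On proper coverings of Artin stacks}, Adv. Math. 198 (2005), 93--106.

\bibitem[Ols07]{Ols07} M. Olsson, \emph{(Log) twisted curves}, Compos. Math. 143 (2007), 476--494.

\bibitem[Sei87]{Sei87} W. K. Seiler, \emph{Global moduli for elliptic surfaces with a section}, Compos. Math. 62 (1987), 169--185.

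\bibitem[Sei88]{Sei88} W. K. Seiler, \emph{Deformations of Weierstrass elliptic surfaces}, Math. Ann. 281 (1988), 263--278.

\bibitem[Vak00]{Vak} R. Vakil, \emph{The enumerative geometry of rational and elliptic curves in projective space}, J. Reine Angew. Math. 529 (2000), 101--153.

\end{thebibliography}

\end{document}
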